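\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\Pro{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cR{\mathcal{R}}
\def\lq{\underline{q}}
\def\uq{\overline{q}}

\begin{document}

\title{A phase transition in the blow-up profile of the stochastic heat equation with superlinear reaction and multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
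\maketitle

\begin{abstract}
We determine how nonnegative solutions of the stochastic heat equation with reaction $u^\beta$ and multiplicative space-time white noise explode. The noise coefficient grows like $u^\gamma$ with $0<\gamma<\frac{\beta+3}{4}$, or like $u^{\frac{\beta+3}{4}}(\log u)^{-\theta}$ with $\theta>1$. Almost every explosion occurs at a single point and at the ODE rate, but its shape undergoes a phase transition. For power noise, and for $\theta>\frac32$, the shape is the deterministic Herrero--Vel\'azquez profile. For $\theta\le\frac32$ that profile has probability zero. The curvature at the peak is then governed by a three-dimensional Bessel process with a Riccati drift, and we compute its limit law. When $\theta<\frac32$, the logarithmic exponent of the singularity changes and its amplitude has a Fr\'echet distribution.
\end{abstract}

\section{Introduction}
We describe the singularity that forms when a nonnegative solution of
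\begin{equation}\label{eq:SPDE}
\frac{\partial u}{\partial t}(t,x)=\frac{\partial^2u}{\partial x^2}(t,x)+b(u(t,x))+\sigma(u(t,x))\dot W(t,x)
\end{equation}
explodes. Space is the circle $D=\R/2\pi\mathbb Z$, the noise $\dot W$ is white in space and time, and $b(u)=u^\beta$ for large $u$. We show that noise too weak to affect the rate of explosion can replace the deterministic singularity by a random one with different asymptotics.

Earlier work on \eqref{eq:SPDE} asks whether explosion happens. For $b=0$ and $\sigma(u)=u^\gamma$, it is possible exactly when $\gamma>\frac32$ \cite{Mu91,Mu00,S-crit}. For bounded nondegenerate $\sigma$, it is decided by Osgood's condition on $b$ \cite{BG,FN}. Dalang, Khoshnevisan and Zhang \cite{DKZ} began the study of equations in which both coefficients are superlinear. Salins \cite{S-source} proved that noise prevents explosion when $\frac{\beta+1}2<\gamma\le\frac32$. Following Joseph and Ovhal \cite{JO}, Salins and Zhang \cite{SZ} proved explosion with positive probability when $0<\gamma<\frac{\beta+3}4$. The exponent $\frac{\beta+3}4$ is the one for which diffusion, reaction and noise scale in the same way. These papers do not give the rate, the location or the shape of an explosion.

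Without noise, those questions have classical answers. Let $T$ be the explosion time. At a blow-up point $X$ the solution grows like the solution of $u'=u^\beta$ \cite{GK85,GK89}. Herrero and Vel\'azquez \cite{HV93} classified the possible shapes, and proved in \cite{HV92} that generic one-dimensional solutions explode at one point, with
\begin{equation}\label{eq:HV}
u(T,X+x)\sim\left[\frac{8\beta\,|\log|x||}{(\beta-1)^2x^2}\right]^{\frac1{\beta-1}}\qquad\text{as }x\to0 .
\end{equation}
This profile is stable \cite{MZ97}, and a space-time form of it is proved in \cite{So}. Flatter profiles \cite{BK} and explosions at several points \cite{Me} also exist. For stochastic Schr\"odinger equations, Fan, Su and Zhang \cite{FSZ} constructed solutions that retain the deterministic blow-up law. We know of no earlier result on the blow-up profile of \eqref{eq:SPDE} with multiplicative noise.

We treat the whole power range of \cite{SZ} and a logarithmic window at its boundary.

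\begin{assumption}\label{assum}
The initial datum is continuous and nonnegative. The functions $b,\sigma:[0,\infty)\to\R$ are locally Lipschitz, with $b(0)\ge0$ and $\sigma(0)=0$. There are $\beta>1$ and $\lambda>0$ such that, for all large $u$, $b(u)=u^\beta$ and either
\begin{enumerate}
\item[(a)] $\sigma(u)=\lambda u^\gamma$, where $0<\gamma<\frac{\beta+3}4$, or
\item[(b)] $\sigma(u)=\lambda u^{\frac{\beta+3}4}(\log u)^{-\theta}$, where $\theta>1$.
\end{enumerate}
\end{assumption}

Write $\alpha=\frac1{\beta-1}$ and $\kappa=\alpha^\alpha$, so that $\kappa(T-t)^{-\alpha}$ solves $u'=u^\beta$. Let $G_t$ be the heat kernel on $D$. The \emph{curvature} at a blow-up point $X$ is
\begin{equation}\label{eq:q}
q(s)=-\frac{2\beta}\kappa\,e^{-(\alpha+1)s}\,\partial_x^2\big(G_{e^{-s}}*u(T-e^{-s})\big)(X).
\end{equation}
In case (b), define $\varsigma>0$ by
\begin{equation}\label{eq:varsigma}
\varsigma^2=\frac{3\beta^2\lambda^2(\beta-1)^{2\theta-\frac12}}{8\sqrt{2\pi}}.
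\end{equation}

\begin{theorem}\label{thm:main}
Let Assumption \ref{assum} hold and suppose $\Pro(T<\infty)>0$. Almost surely on $\{T<\infty\}$, there is exactly one blow-up point $X$, the solution extends continuously to $\{T\}\times(D\setminus\{X\})$, and $(T-t)^\alpha\max_xu(t,x)\to\kappa$. Moreover, $q(s)>0$ for large $s$, and as $(t,x)\to(T,0)$ with $t\le T$ and $x\neq0$,
\begin{equation}\label{eq:profile}
u(t,X+x)\sim\left[(\beta-1)(T-t)+\frac{(\beta-1)^2}{4\beta}\,q\big(2|\log|x||\big)\,x^2\right]^{-\alpha}.
\end{equation}
As $s\to\infty$, the curvature behaves as follows.
\begin{enumerate}
\item[(i)] In case (a), and in case (b) with $\theta>\frac32$, we have $s\,q(s)\to1$ almost surely on $\{T<\infty\}$.
\item[(ii)] In case (b) with $\theta=\frac32$, the law of $s\,q(s)$ given $T<\infty$ converges to the law on $(0,\infty)$ with density proportional to
\[
z^2\exp\big(\varsigma^{-2}(z^2-\tfrac23z^3)\big).
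\]
\item[(iii)] In case (b) with $1<\theta<\frac32$, for every $z>0$,
\[
\Pro\big(s^{2\theta/3}q(s)>z\ \big|\ T<\infty\big)\longrightarrow\exp\Big(-\frac{2z^3}{3\varsigma^2}\Big).
\]
\end{enumerate}
\end{theorem}

The theorem applies to almost every explosion, from any initial datum. The next result shows that explosions do occur in both cases.

\begin{proposition}\label{prop:occurs}
Under Assumption \ref{assum}, if $u(0,\cdot)\equiv L$, then $\Pro(T<\infty)\to1$ as $L\to\infty$.
\end{proposition}

\begin{example}
Take $b(u)=u^3$. If $\sigma(u)$ grows like $u^\gamma$ with $0<\gamma<\frac32$, or like $u^{3/2}(\log u)^{-\theta}$ with $\theta>\frac32$, then almost every explosion satisfies
\[
u(T,X+x)\sim|x|^{-1}\sqrt{6|\log|x||}.
\]
If instead $1<\theta<\frac32$, then $u(T,X+x)$ has order $|x|^{-1}|\log|x||^{\theta/3}$, with a prefactor that remains random as $x\to0$.
\end{example}

\begin{corollary}\label{cor:main}
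In the setting of Theorem \ref{thm:main}, condition on $T<\infty$. The law \eqref{eq:HV} has probability one in case (i), and probability zero in cases (ii) and (iii). In case (iii), as $x\to0$,
\[
\frac{x^2\,u(T,X+x)^{\beta-1}}{(2|\log|x||)^{2\theta/3}}\ \Longrightarrow\ \frac{4\beta}{(\beta-1)^2}\Big(\frac{3\varsigma^2}2\,\mathsf E\Big)^{-1/3},
\]
where $\mathsf E$ is exponential with mean one. In all cases, the $L^1$ norm almost surely diverges at time $T$ if $\beta\le3$ and stays bounded if $\beta>3$.
\end{corollary}

Here is a heuristic explanation. Without noise, $q'\approx-q^2$, which gives \eqref{eq:HV}. In case (b), the noise adds a term $\varsigma s^{-\theta}dB$. It also moves the peak, and this motion is correlated with the third derivative of the solution. The resulting It\^o correction leads to
\begin{equation}\label{eq:heuristic}
dq\approx\Big(\frac{\varsigma^2s^{-2\theta}}q-q^2\Big)ds+\varsigma s^{-\theta}dB .
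\end{equation}
The two drifts balance at $q\approx s^{-2\theta/3}$, which competes with $1/s$ exactly when $\theta\le\frac32$. The repulsive drift keeps $q$ above the noise level $s^{-\theta}$ when $\theta>1$. Our proof uses this fact, and we make no claim about $\theta\le1$.

The main obstacle to making \eqref{eq:heuristic} rigorous is that $T$ and $X$ depend on the future of the noise. We first prove a small ball estimate at deterministic candidates for $(T,X)$. Summing it over candidates shows that competing peaks disappear quickly. A supermartingale argument shows that the surviving peak cannot stay flat. We can then follow that peak by an adapted procedure.

Several ingredients are borrowed. Similarity variables are due to Giga and Kohn \cite{GK85}. The separation of Hermite modes and the use of delayed smoothing come from \cite{FK,HV93}. Section \ref{S:rate} adapts the Liouville method of \cite{MZ98,PQS}, and the change of center in Section \ref{S:profile} follows an idea used in \cite{MZ21}. The moment bound in Section \ref{S:smallball} is of the type found in \cite{CD}. Deterministic perturbations have been used to remove degenerate singularities in \cite{HV92} and, for mean curvature flow, in \cite{Sz}.

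Section \ref{S:setup} sets up the notation. Section \ref{S:rate} finds the rate of explosion. Section \ref{S:smallball} contains the small ball estimate, and Section \ref{S:point} deduces that the blow-up point is unique. Section \ref{S:profile} expresses the profile in terms of $q$. Section \ref{S:curvature} analyzes $q$ and completes the proofs.

\section{Local mild solutions and similarity variables}\label{S:setup}
Truncating $b$ and $\sigma$ at level $L$ gives a Lipschitz equation with a unique continuous mild solution. This solution is nonnegative by comparison \cite{Mu91b,Ko}. The truncated solutions agree until their maxima reach $L$, and $T$ is the limit of these hitting times. This defines the local mild solution $u$ on $[0,T)$. A point $x$ is a \emph{blow-up point} if $u$ is unbounded in every neighborhood of $(T,x)$. The filtration $(\F_t)$ satisfies the usual conditions.

We regard functions on $D$ as periodic functions on $\R$. Let $\Gamma_n$ be a set of $\lceil2\pi e^{n/2}\rceil$ equally spaced points of $D$. Constants $c,C>0$ may change from line to line. In almost sure statements, the meaning of ``large'' and the constants may depend on the outcome.

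The strength of the noise at time scale $e^{-s}$ is
\[
\e(s)=e^{-(\alpha+\frac14)s}\sigma(\kappa e^{\alpha s}).
\]
In case (a), fix $\delta\in(0,\frac15]$ with $\e(s)=O(e^{-2\delta s})$, and put $\omega(s)=e^{-\delta s}$. In case (b), $\e(s)\sim\lambda\kappa^{\frac{\beta+3}4}(\alpha s)^{-\theta}$, and we put
\[
\nu=\min\Big\{\frac1{200},\frac{\theta-1}{10}\Big\},\qquad\omega(s)=s^{\nu-\theta}.
\]

\subsection{Stochastic convolutions}
For integers $K,n\ge1$ and $i\ge0$, and for $ie^{-n}\le t\le(i+K)e^{-n}$, let
\[
Z_{K,n,i}(t,x)=\int_{ie^{-n}}^{t\wedge T}\int_DG_{t-r}(x-y)\,\sigma\big(u(r,y)\wedge Ke^{\alpha n}\big)W(dy\,dr),
\]
where the integral is zero if $T\le ie^{-n}$.

\begin{lemma}\label{lem:noise}
For large $n$, with constants independent of the initial datum, and for all $x_0\in D$ and $z>0$,
\begin{gather}
\Pro\Big(\sup_{t,x}\frac{|Z_{K,n,i}(t,x)|}{1+e^{n/2}|x-x_0|}>z\,e^{\alpha n}\e(n)\ \Big|\ \F_{ie^{-n}}\Big)\le C_Ke^{-c_Kz^2},\label{eq:tail}\\
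\Pro\Big(\sup_{i\le Ke^n}\sup_{t,x}|Z_{K,n,i}|>n^{3/4}e^{\alpha n}\e(n)\Big)\le C_Ke^{-n}.\label{eq:global}
\end{gather}
Almost surely, for all $K,n,i$, the identity $(\partial_t-\partial_x^2)(u-Z_{K,n,i})=b(u)$ holds in the sense of distributions on the open set where $ie^{-n}<t<T\wedge(i+K)e^{-n}$ and $u<Ke^{\alpha n}$.
\end{lemma}
\begin{proof}
The truncated coefficient is bounded by $C_Ke^{(\alpha+1/4)n}\e(n)$. Consider $e^{-\alpha n}\e(n)^{-1}Z_{K,n,i}$ in the variables $(e^nt,e^{n/2}x)$. By the exponential martingale inequality and the usual heat kernel bounds, its increments are conditionally subgaussian for the metric $|t-t'|^{1/4}+|x-x'|^{1/2}$. Chaining gives a Gaussian tail for the supremum over a unit box. Summing over boxes gives \eqref{eq:tail} and \eqref{eq:global}.

Tested against a smooth function, the two sides of the identity differ by a stochastic integral. Its quadratic variation vanishes on the event that the support of the test function lies in the stated set. A countable dense family of test functions gives the claim.
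\end{proof}

\subsection{Similarity variables}
A \emph{frame} is a pair $(t_*,x_*)$. In this frame we write
\[
w(s,y)=e^{-\alpha s}u(t_*-e^{-s},x_*+e^{-s/2}y),\qquad v=w-\kappa .
\]
In the frame $(T,x)$ these functions are denoted by $w_x$ and $v_x$. Let $\rho(y)=(4\pi)^{-1/2}e^{-y^2/4}$. We write $\|\cdot\|_p$ for the norm of $L^p(\rho\,dy)$, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product when $p=2$. Frames are related by
\begin{equation}\label{eq:frames}
w(s,y)=\vartheta^\alpha w_x(s',z+\vartheta^{1/2}y),\quad e^{-s'}=e^{-s}+T-t_*,\quad\vartheta=e^{s'-s},\quad z=e^{s'/2}(x_*-x).
\end{equation}
By Cauchy--Schwarz, $\|f(z+\vartheta^{1/2}\,\cdot)\|_p\le C\|f\|_{2p}$ when $z$ is bounded and $\frac12\le\vartheta\le\frac32$.

Put $\cA=\partial_y^2-\frac y2\partial_y$ and $\cL=\cA+1$. The operator $\cL$ is self-adjoint on $L^2(\rho\,dy)$, and the Hermite polynomial of degree $j$ has eigenvalue $1-\frac j2$. The kernel of $\cL$ is spanned by $h(y)=y^2-2$. While $w\le2\kappa$, the drift of $v$ is $\cL v+F(v)+O(e^{-s})$, where
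\[
F(v)=(\kappa+v)^\beta-\kappa^\beta-\alpha\beta v=\frac\beta{2\kappa}v^2+O(|v|^3).
\]
For $0\le j\le3$, define
\begin{equation}\label{eq:aj}
a_j(s)=-\frac{2\beta}\kappa\,\frac{d^j}{dz^j}\Big|_{z=0}\int v(s,y+z)\rho(y)\,dy .
\end{equation}
The projection of $v$ on the kernel of $\cL$ is $-\frac\kappa{4\beta}a_2h$. In the frame $(T,X)$ we have $a_2=q$.

Suppose that a frame is deterministic, or is known at a stopping time. Test \eqref{eq:SPDE} against derivatives of $G_{t_*-t}(x_*-\cdot)$. From that time on, while $w\le2\kappa$, this gives
\begin{equation}\label{eq:Ito}
da_j=\big((1-\tfrac j2)a_j+F_j\big)ds+dm_j,\qquad d[m_i,m_j]=\frac{4\beta^2}{\kappa^2}\e(s)^2\big(c_{ij}+O(\|v\|+e^{-s})\big)ds .
\end{equation}
Here the $m_j$ are continuous martingales and $c_{ij}=\int\rho^{(i)}\rho^{(j)}dy$. In particular,
\begin{equation}\label{eq:cij}
c_{01}=c_{12}=0,\qquad c_{22}=-c_{13}=\frac3{32\sqrt{2\pi}} .
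\end{equation}
In case (b), $\frac{4\beta^2}{\kappa^2}\e(s)^2c_{22}\sim\varsigma^2s^{-2\theta}$.

In any frame, $F_j$ denotes the functional \eqref{eq:aj} applied to $F(v)+O(e^{-s})$. Thus $|F_j|\le C\min\{\|v\|^{3/2},\|v\|_4^2\}+Ce^{-s}$. Since $\int h^3\rho\,dy=64$, H\"older's inequality shows that as $q\to0$ with $e^{-s}=o(q^2)$,
\begin{equation}\label{eq:Riccati}
\big\|v+\tfrac\kappa{4\beta}qh\big\|=o(|q|)\ \text{ and }\ \|v\|_4=O(|q|)\quad\Longrightarrow\quad F_2=-(1+o(1))q^2 .
\end{equation}

We will use Nelson's inequality \cite{Ne}: $\|e^{r\cA}f\|_{p'}\le\|f\|_p$ when $1<p\le p'$ and $p'-1\le e^r(p-1)$.

\begin{lemma}\label{lem:linear}
Let $1\le r\le2$, and let $\psi$ be a bounded solution of $\partial_s\psi=(\cL+V)\psi+g$ on $[0,r]$, with $|V|\le C_0$. Then
\[
\|\psi(r)-e^{r\cL}\psi(0)\|\le C\sup_s\|V(s)\|^{1/5}\,\|\psi(0)\|+C\int_0^r\|g(s)\|\,ds .
\]
\end{lemma}
\begin{proof}
The maximum principle gives
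\begin{equation}\label{eq:dominate}
|\psi(s)|\le Ce^{s\cA}|\psi(0)|+C\int_0^se^{(s-s')\cA}|g(s')|\,ds'.
\end{equation}
By Duhamel's formula, it is enough to bound $\|e^{(r-s)\cA}(|V|e^{s\cA}|\psi(0)|)\|$ by $\|V\|_{10}\|\psi(0)\|$, because $\|V\|_{10}\le C\|V\|^{1/5}$. If $s\ge\frac12$, the inner semigroup maps $L^2$ to $L^{5/2}$, and H\"older's inequality applies. If $s\le\frac12$, the product is bounded in $L^{5/3}$, which the outer semigroup maps to $L^2$.
\end{proof}

\section{The rate of explosion}\label{S:rate}
The following Liouville theorem combines \cite[Corollary 1.6]{MZ98} with the universal bound of \cite{PQS}; see \cite[Section 1.2]{Q}.

\begin{proposition}\label{prop:Liouville}
For $\beta>1$, every nonnegative classical solution of $U_t=U_{yy}+U^\beta$ on $(-\infty,t_0)\times\R$ equals $\kappa(c-t)^{-\alpha}$ for some $c\in[t_0,\infty]$. The value $c=\infty$ means $U=0$.
\end{proposition}

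Fix an outcome with $T<\infty$ for which, for each $K$, the event in \eqref{eq:global} occurs for only finitely many $n$. Almost every explosion has this property.

\begin{lemma}\label{lem:compact}
Let $r_k\to0$, $\tau_k\le T$, $\zeta_k\in D$ and $U_k(t,y)=r_k^{2\alpha}u(\tau_k+r_k^2t,\zeta_k+r_ky)$. Suppose that the $U_k$ are defined and uniformly bounded on $(a,a')\times(-R,R)$. Then a subsequence converges to a classical solution of $U_t=U_{yy}+U^\beta$, uniformly on $[a+\eta,a')\times[-R+\eta,R-\eta]$ for every $\eta>0$.
\end{lemma}
\begin{proof}
Choose $n$ with $e^{-n}$ comparable to $r_k^2$, and choose $K$ and $i$ so that the identity in Lemma \ref{lem:noise} holds on the cylinder. The rescaled $Z_{K,n,i}$ tends uniformly to zero, since $n^{3/4}\e(n)\to0$. After subtracting it from $U_k$, we have a bounded solution of the heat equation with bounded source $U_k^\beta+o(1)$. Interior parabolic regularity gives the result.
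\end{proof}

\begin{proposition}\label{prop:rate}
The following statements hold almost surely on $\{T<\infty\}$.
\begin{enumerate}
\item[(i)] $\limsup_{s\to\infty}\sup_{x}w_x(s,0)\le\kappa$. For any $s_k\to\infty$ and $\zeta_k\in D$, a subsequence of $w_{\zeta_k}(s_k+s,y)$ converges locally uniformly to $\kappa(1+ce^s)^{-\alpha}$, for some $c\in[0,\infty]$.
\item[(ii)] Let $0<\eta<\kappa$. For large $s$ and all $x$, if $w_x(s,0)\le\kappa-\eta$, then $w_x(s',0)\le\kappa-\frac\eta2$ for all $s'\ge s$.
\item[(iii)] For small $\eta>0$ there are $s_\eta$ and a deterministic $n_\eta$ with the following property. If $w_x(s,0)\ge\frac\kappa4$, then $|v_x(s',y)|\le\eta$ for $|y|\le1/\eta$ and $s_\eta\le s'\le s-n_\eta$.
\item[(iv)] If $c>0$ in (i), then along that subsequence
\[
U_k(t,y):=e^{-\alpha s_k}u(T+e^{-s_k}t,\zeta_k+e^{-s_k/2}y)\longrightarrow\kappa(c-t)^{-\alpha}
\]
uniformly on $[-1,0)\times[-1,1]$.
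\item[(v)] A blow-up point exists, and $v_X(s)\to0$ locally uniformly at each blow-up point $X$. Away from the blow-up points, $u$ extends continuously to time $T$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Let $\tau_k$ be the first time that $\max u=2^k$, let $\zeta_k$ be a maximizer, and let $r_k^2=2^{-k/\alpha}$. Suppose that $\tau_{k+1}-\tau_k>\alpha r_k^2$ infinitely often. Lemma \ref{lem:compact} then produces a solution on $(-\infty,\alpha)\times\R$ with $U\le2$ and $U(0,0)=1$. By Proposition \ref{prop:Liouville}, $U=\kappa(\alpha-t)^{-\alpha}$, which is unbounded. Hence $T-\tau_k\le Cr_k^2$, and $u\le C(T-t)^{-\alpha}$ near $T$. Now apply the same two results with $\tau_k=T$ and $r_k^2=e^{-s_k}$.

(ii) Suppose this fails along $s_k\to\infty$. Let $s_k'$ be the first subsequent time at which the level $\kappa-\frac\eta2$ is reached. The limit in (i) around $s_k'$ is strictly decreasing, so $s_k'-s_k\to0$. This contradicts locally uniform convergence.

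(iii) By (i), if $n_\eta$ is large enough, then $w_x(s-n_\eta,0)>\kappa-\frac\eta4$ for large $s$. By (ii), $w_x(s',0)>\kappa-\frac\eta2$ at all earlier large times. Use (i) again.

(iv) By (i) and (ii), there is $\kappa'<\kappa$ such that $U_k\le\kappa'(-t)^{-\alpha}$ on $[-1,0)\times[-3,3]$. It suffices, by Lemma \ref{lem:compact}, to bound $U_k$ uniformly on $[-\frac12,0)\times[-2,2]$.

If there is no such bound, start from points where $U_k=M_k\to\infty$, and put $R_k=M_k^{1/(4\alpha)}$. At a point with value $L$, inspect the backward parabolic cylinder of radius $R_kL^{-1/(2\alpha)}$. If it contains a value above $2L$, move to that point and repeat. The total displacement is $o(1)$. The procedure stops because time does not increase and $U_k$ is locally bounded. Rescaling at the last point gives an ancient solution with $U(0,0)=1$ and $U\le\kappa'(-t)^{-\alpha}$. This contradicts Proposition \ref{prop:Liouville} as $t\to-\infty$.

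(v) Existence follows from compactness of $D$. At a blow-up point, (iv) rules out $c>0$. Near any other point, $u-Z_{K,1,0}$ solves a heat equation with bounded source if $K$ is large, so it is continuous up to $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:occurs}]
Let $\Omega_L$ be the event that none of the events in \eqref{eq:global} occurs for $K\le K_L$ and $n\ge\frac1{2\alpha}\log L$. If $K_L\to\infty$ slowly enough, then $\Pro(\Omega_L)\to1$. Let $\tau_j$ be the first time that $\max u=2^jL$. We claim that, for large $L$, on $\Omega_L$ we have $\tau_{j+1}-\tau_j\le\alpha(2^jL)^{-1/\alpha}$ for all $j\ge0$. This implies $T<\infty$.

Otherwise, take $L\to\infty$ and outcomes in $\Omega_L$ violating the claim. Rescale at the first failing $j$, as in the proof of (i). The proof of Lemma \ref{lem:compact} gives a limit with $U(0,0)=1$ and $U\le2$ for $t<\alpha$. This limit is either ancient or starts at a finite time from constant data. It is therefore independent of $y$, by Proposition \ref{prop:Liouville} or by uniqueness of bounded solutions. So $U=\kappa(\alpha-t)^{-\alpha}$, a contradiction.
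\end{proof}

\section{A small ball estimate}\label{S:smallball}
Let $\Pi_i$ be the orthogonal projection onto polynomials of degree at most $i$. Consider $J\le3$ deterministic frames $(t_*,x^j)$, with rescaled solutions $w^j=\kappa+v^j$. Given integers $m<n$ and numbers $\eta_0,\varrho>0$, let $\cE$ be the event that $T>t_*-e^{-n}$ and that, for every $j$ and every $s\in[m,n]$,
\[
\sup_yw^j(s,y)\le2\kappa,\qquad\inf_{|y|\le1}w^j(s,y)\ge\frac\kappa2,\qquad\|v^j(s)\|\le\eta_0,\qquad\|\Pi_1v^j(n)\|\le\varrho .
\]
The exponent $\frac32$ below is the sum of the two positive eigenvalues of $\cL$.

\begin{proposition}\label{prop:smallball}
For every $\eta>0$ there are $\eta_0\in(0,1)$, $m_0$ and $C$ such that the following holds. Suppose that $m\ge m_0$, $R:=n-m\le m^{3/2}$ and $e^{-R}\le\varrho\le1$, and that the $x^j$ are at mutual distances at least $me^{-m/2}$. Then
\[
\Pro\big(\cE\mid\F_{t_*-e^{-m}}\big)\le C\e(m)^{-6}e^{\eta R}\big(\varrho^2e^{-3R/2}\big)^J .
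\]
\end{proposition}
\begin{proof}
Put $\tau_k=t_*-e^{-k}$. By the Markov property, we may start from arbitrary deterministic data at time $\tau_m$. We may assume $\eta\le1$.

\emph{Step 1: shifts of the noise.} For a large constant $M$, let
\[
d_i=M\varrho\,\e(m)^{-1}e^{-(1-\frac i2-\frac\eta{12})R},\qquad i=0,1 .
\]
Let $\mathcal M$ consist of the tuples $\mu=(\mu_1,\dots,\mu_J)$ with $\mu_j(y)=\mu_{j0}+\mu_{j1}y$ and $\mu_{ji}\in d_i\mathbb Z\cap[-1,1]$. Then $(d_0d_1)^{-J}\le|\mathcal M|\le e^{CR}$. With $s=-\log(t_*-t)$ and $y_j=e^{s/2}(x-x^j)$, define a function on $[\tau_m,t_*)\times D$ by
\[
f^\mu(t,x)=e^{3s/4}\mathbf 1_{[m,m+1]}(s)\sum_j\mathbf 1_{\{|y_j|\le1\}}\big(e^{(m+1-s)\cL}\mu_j\big)(y_j).
\]
Its $L^2(dt\,dx)$ norm is bounded. Let $u^\mu$ be the solution driven by $\dot W+f^\mu$, and let $\cE^\mu$ be the corresponding event. The Cameron--Martin theorem and H\"older's inequality give $\Pro(\cE)\le C_p\Pro(\cE^\mu)^{1-1/p}$ for every $p>1$. We will prove that
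\begin{equation}\label{eq:disjoint}
\Pro(\cE^\mu\cap\cE^{\mu'})\le Re^{-cm^2}\qquad\text{for }\mu\ne\mu'.
\end{equation}
Since $R\le m^{3/2}$, Bonferroni's inequality then gives $\sum_\mu\Pro(\cE^\mu)\le2$. Thus $\Pro(\cE)\le C_p(2/|\mathcal M|)^{1-1/p}$, and taking $p$ large proves the proposition.

Fix $\mu\ne\mu'$. Choose $j$ maximizing $\|\mu_j-\mu_j'\|$, put $\ell=\mu_j-\mu_j'$, and let $i\in\{0,1\}$ be the degree of $\ell$. Then $\|\ell\|\ge d_i$.

\emph{Step 2: the noise in the difference equation.} The difference $\Phi=u^\mu-u^{\mu'}$ vanishes at $\tau_m$ and solves
\[
\partial_t\Phi=\partial_x^2\Phi+B\Phi+\Sigma\Phi\dot W+\sigma(u^\mu)(f^\mu-f^{\mu'}).
\]
Here $\Sigma$ is the difference quotient of $\sigma$, and $B$ is the difference quotient of $b$ plus $\Sigma f^{\mu'}$. Set $B$, $\Sigma$ and the last term equal to zero once either solution exceeds $2\kappa(t_*-t)^{-\alpha}$. On $\cE^\mu\cap\cE^{\mu'}$, this does not change $\Phi$ before $\tau_n$. On $[\tau_k,\tau_{k+1}]$, Assumption \ref{assum} now gives $|B|\le Ce^k$ and $|\Sigma|\le Ce^{k/4}/m$.

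Let $\chi=|\Phi(\tau_k)|$ if $k>m$. If $k=m$, let $\chi$ be the constant $e^{\alpha m}\e(m)\|\ell\|$; the contribution of the last term of the equation is then at most $C\chi$. The product $G_{t-r}(x-\cdot)G_r(\cdot-z)$ equals $G_t(x-z)$ times a mixture of translates of $G_{r(t-r)/t}$. Minkowski's inequality therefore gives, for $t\le1$,
\begin{equation}\label{eq:bridge}
\int_0^t\big\|G_{t-r}(x-\cdot)\,(G_r*\chi)\big\|^2_{L^2(D)}\,dr\le C\sqrt t\,\big(G_t*\chi(x)\big)^2 .
\end{equation}
Condition on $\F_{\tau_k}$, and set
\[
S(t)=\sup_{\tau_k\le t'\le t}\ \sup_x\frac{\|\Phi(t',x)\|_{L^p(\Omega)}}{G_{t'-\tau_k}*\chi(x)} .
\]
To ensure finiteness, add a positive constant to $\chi$ and send it to zero at the end. Let $I$ be the stochastic convolution of $\Sigma\Phi$ started at $\tau_k$. The Burkholder--Davis--Gundy inequality, with constant $C\sqrt p$, and \eqref{eq:bridge} give
\[
\|I(t,x)\|_{L^p(\Omega)}\le C\sqrt p\,m^{-1}S(t)\,G_{t-\tau_k}*\chi(x).
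\]
Hence $S(t)\le C+Ce^k\int_{\tau_k}^tS+C\sqrt p\,m^{-1}S(t)$. By Gronwall's lemma, $S\le C$ for $2\le p\le cm^2$.

Let $\phi$, $Y$ and $\chi_k$ be the rescalings of $\Phi$, $I$ and $\chi$ in the frame $(t_*,x^j)$. Minkowski's inequality bounds the $L^p(\Omega)$ norm of $\|Y(s)\|$ by $C\sqrt p\,m^{-1}\|\chi_k\|$. Apply Chebyshev's inequality with $p=c\eta_0^2m^2$. Outside an event of probability $Re^{-cm^2}$,
\begin{equation}\label{eq:Ysmall}
\|Y(k+1)\|+\int_k^{k+1}\|Y(s)\|\,ds\le\eta_0\|\chi_k\|\qquad\text{for all }m\le k<n .
\end{equation}
It remains to show that \eqref{eq:Ysmall} is incompatible with $\cE^\mu\cap\cE^{\mu'}$.

\emph{Step 3: separation.} Suppose that all three hold. On $[k,k+1]$, the function $\psi=\phi-Y$ solves
\[
\partial_s\psi=(\cL+V)\psi+(V+\alpha\beta)Y+g,\qquad|V|\le C,\quad\|V\|\le C(\eta_0+m^{-1}).
\]
The source $g$ vanishes for $s>m+1$ and satisfies $|g|\le C\e(m)\|\ell\|$. For $|y|\le1$, it is $e^{(m+1-s)\cL}\ell$ multiplied by a function that is at least $c\,\e(m)$. It vanishes for $1<|y|<m-1$. By self-adjointness,
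\[
\Big\langle\int_m^{m+1}e^{(m+1-s)\cL}g\,ds,\ \ell\Big\rangle=\int_m^{m+1}\big\langle g,e^{(m+1-s)\cL}\ell\big\rangle\,ds\ge c\,\e(m)\|\ell\|^2 .
\]
By \eqref{eq:dominate} and \eqref{eq:Ysmall}, the other contributions to $\phi(m+1)$ have norm at most $C(\eta_0+m^{-1})\e(m)\|\ell\|$. So, for small $\eta_0$ and large $m$,
\[
\|\Pi_i\phi(m+1)\|\ge c\,\e(m)d_i,\qquad\|(1-\Pi_i)\phi(m+1)\|\le\Lambda\|\Pi_i\phi(m+1)\|,
\]
where $c$ and $\Lambda$ do not depend on $\eta_0$. For $k>m$, Lemma \ref{lem:linear} gives
\[
\|\phi(k+1)-e^\cL\phi(k)\|\le C(\eta_0+m^{-1})^{1/5}\|\phi(k)\| .
\]
The operator $e^\cL$ multiplies norms by at least $e^{1-i/2}$ on the range of $\Pi_i$, and by at most $e^{1/2-i/2}$ on its orthogonal complement. If $\eta_0$ is small and $m$ is large, the inequality involving $\Lambda$ is therefore preserved at every step, and $\|\Pi_i\phi\|$ grows by a factor of at least $e^{1-i/2-\eta/12}$. Thus $\|\Pi_1\phi(n)\|\ge cM\varrho$. On $\cE^\mu\cap\cE^{\mu'}$ this norm is at most $2\varrho$, which is a contradiction for large $M$.
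\end{proof}

We record how actual explosions produce the event $\cE$. By Proposition \ref{prop:rate}(iii) and \eqref{eq:frames}, there is an integer $n_1=n_1(\eta_0)$ such that the following holds almost surely on $\{T<\infty\}$, for large $m$ and all $n>m$.
\begin{quote}
$(*)$ Suppose that each $x^j$ lies within $e^{-n/2}$ of a point $x$ satisfying $w_x(s,0)\ge\kappa/4$ for some $s\ge n+n_1-1$. If $0\le T-t_*\le e^{-n}/n$, then $\cE$ occurs with $\varrho=1$.
\end{quote}

\section{Uniqueness of the blow-up point}\label{S:point}
\subsection{One blow-up point -- Assumption \ref{assum}(a)}
\begin{lemma}\label{lem:one-a}
In case (a), almost surely there is at most one blow-up point.
\end{lemma}
\begin{proof}
Fix $K$, and suppose that $T\le K$ and that two blow-up points are at distance at least $1/K$. Take $m=\lceil n^{3/4}\rceil$. By $(*)$, for every large $n$, the event $\cE$ with $J=2$ and $\varrho=1$ occurs for some $t_*\in n^{-1}e^{-n}\mathbb Z\cap[0,K]$ and some $x^1,x^2\in\Gamma_n$ at distance at least $1/(2K)$. There are at most $Cne^{2n}$ choices. By Proposition \ref{prop:smallball} with $\eta=\frac1{10}$, each has probability at most $e^{-2.9n+o(n)}$. Let $n\to\infty$.
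\end{proof}

\subsection{One blow-up point -- Assumption \ref{assum}(b)}
In this case we need a quantitative statement and an adapted approximation of $(T,X)$. Define
\[
H_n(t,x)=e^{-\alpha n}G_{e^{-n}}*u(t)(x),\qquad t_n=\inf\Big\{t<T:\ \sup_{j\ge n}\max_xH_j(t,x)\ge\kappa\Big\},
\]
with $\inf\emptyset=\infty$. These stopping times are nondecreasing, and we put $\G_n=\F_{t_n}$. When $t_n<\infty$, let $x_n$ be a measurably chosen maximizer of $H_n(t_n,\cdot)$, and set
\[
q_n=-\frac{2\beta}\kappa e^{-n}\partial_x^2H_n(t_n,x_n)\ge0,\qquad\cC_n=\Big\{x:\ e^{-\alpha n}u(t_n,x)\ge\frac\kappa2\Big\}.
\]
When $t_n=\infty$, set $q_n=0$ and $\cC_n=\emptyset$.

On $\{T=\infty\}$ we have $t_n\to\infty$. On $\{T<\infty\}$, Proposition \ref{prop:rate}(i) and (v) show that $\max_xH_j$ first reaches $\kappa$ at time $T-(1+o(1))e^{-j}$. Consequently, for large $n$,
\begin{equation}\label{eq:tn}
T-t_n\sim e^{-n},\qquad H_n(t_n,x_n)=\kappa,\qquad e^{-\alpha n}u(t_n,x_n)\to\kappa ,
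\end{equation}
where the last statement uses (i) again. In particular, $\cC_n$ contains $x_n$ and every blow-up point when $n$ is large.

\begin{lemma}\label{lem:one-b}
In case (b), almost surely on $\{T<\infty\}$, we have $\operatorname{diam}\cC_n\le e^{n^\nu-n/2}$ for all large $n$. In particular, the blow-up point is unique.
\end{lemma}
\begin{proof}
Let $N_n$ be the number of points of $\Gamma_n$ within $e^{-n/2}$ of $\cC_n$. Use Proposition \ref{prop:smallball} with $\eta=\frac1{10}$ and $\varrho=1$. Take $J\in\{2,3\}$, $m^{\nu/2}\le R\le7m$ and $n=m+R$. Consider frames satisfying
\[
t_*\in n^{-1}e^{-n}\mathbb Z,\qquad e^{-m}\le t_*-t_{m-1}\le4e^{-m},\qquad x^j\in\Gamma_n,\qquad\operatorname{dist}(x^j,\cC_{m-1})\le e^{-n/2},
\]
with the $x^j$ separated as in that proposition. Whether a given tuple qualifies is determined at time $t_*-e^{-m}$, and if it does, $N_{m-1}$ is known then. At most $Cne^R(CN_{m-1}e^{R/2})^J$ tuples qualify. The probability that $N_{m-1}^J\le e^{(J-1.2)R}$ and that $\cE$ occurs for a qualifying tuple is therefore at most $m^Ce^{-R/10}$. This is summable over $m$ and $R$.

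By Proposition \ref{prop:rate}(iii), $\cC_{n+n_1}\subset\cC_{m-1}$ for large $m$. Combining Borel--Cantelli with $(*)$ and \eqref{eq:tn}, we obtain the following implication for all large $m$ and all $R$ as above:
\begin{equation}\label{eq:thin}
J\log N_{m-1}\le(J-1.2)R\ \Longrightarrow\ \cC_{m+R+n_1}\text{ has no $J$ points mutually $2me^{-m/2}$ apart.}
\end{equation}

We claim that $\log N_n=O(n^{\nu/2})$. If not, there are arbitrarily large $n$ at which $n^{-\nu/2}\log N_n$ exceeds $1$ and all its earlier values. For such $n$, put $R=\lceil\frac53\log N_n\rceil$ and $m=n-R-n_1$. Since $N_n\le Ce^{n/2}$, we have $m\ge n/7$. Also $\log N_{m-1}\le\log N_n\le\frac35R$. By \eqref{eq:thin} with $J=3$, two arcs of length $4me^{-m/2}$ cover $\cC_n$. Hence $\log N_n\le\frac12R+C\log n$, which contradicts the choice of $R$.

Finally, apply \eqref{eq:thin} with $J=2$, $R=\lceil n^\nu\rceil$ and $m=n-R-n_1$.
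\end{proof}

\section{The profile}\label{S:profile}
From now on, $X$ is the unique blow-up point. Call $x$ \emph{admissible at time $s$} if we are in case (a), or if we are in case (b) and $|x-X|\le e^{2s^\nu-s/2}$. All statements in this section hold almost surely on $\{T<\infty\}$.

\begin{lemma}\label{lem:step}
For large $s$, for $1\le r\le2$, and for every $x$ admissible at time $s$,
\begin{gather}
\|v_x(s+r)-e^{r\cL}v_x(s)\|\le C\big(\|v_x(s)\|^{6/5}+\omega(s)\big),\label{eq:step}\\
\|v_x(s+2)\|_8\le C\big(\|v_x(s)\|+\omega(s)\big).\label{eq:L8}
\end{gather}
In the frame $(T,X)$, we also have $q(s+1)-q(s)=\int_s^{s+1}F_2+O(\omega(s))$.
\end{lemma}
\begin{proof}
Put $n=\lfloor s\rfloor$, $t_0=T-e^{-s}$ and $i=\lfloor e^nt_0\rfloor$, and take $K$ large. Let $Y$ be the rescaling, in the frame $(T,x)$, of $Z_{K,n,i}(t)-G_{t-t_0}*Z_{K,n,i}(t_0)$. We claim that
\begin{equation}\label{eq:Ybound}
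|Y(s',y)|\le C\omega(s)(1+|y|)\qquad\text{for }s\le s'\le s+2 .
\end{equation}
In case (a), this follows from \eqref{eq:global}. In case (b), consider all $i'$ and all $x_0\in\Gamma_n$ with
\[
0\le i'e^{-n}-t_{n-1}\le3e^{-n},\qquad|x_0-x_{n-1}|\le e^{3n^\nu-n/2}.
\]
There are at most $Ce^{3n^\nu}$ such pairs, and they are known at time $t_{n-1}$. Apply \eqref{eq:tail} to each of them with $z=n^\nu$. By Borel--Cantelli, eventually none of the exceptional events occurs. By \eqref{eq:tn} and Lemma \ref{lem:one-b}, one of the pairs has $i'=i$ and $|x_0-x|\le e^{-n/2}$. This proves \eqref{eq:Ybound}.

The function $\psi=v_x-Y$ satisfies $\psi(s)=v_x(s)$ and
\[
\partial_s\psi=\cL\psi+F(v_x)+\alpha\beta Y+O(e^{-s}).
\]
Projecting on $h$ gives the last assertion. Next write $F(v_x)=V(\psi+Y)$, where $|V|\le C|v_x|$. By \eqref{eq:dominate}, $\|V\|\le C(\|v_x(s)\|+\omega(s))$ on $[s,s+2]$, so Lemma \ref{lem:linear} gives \eqref{eq:step}. Nelson's inequality and \eqref{eq:dominate} give \eqref{eq:L8}, since $7\le e^2$.
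\end{proof}

\begin{lemma}\label{lem:neutral}
As $s\to\infty$, uniformly for $|r|\le2$,
\begin{equation}\label{eq:slow}
\|v_X(s)\|_8\le C\big(|q(s)|+\omega(s)\big),\qquad|q(s+r)-q(s)|\le C\big(|q(s)|^{6/5}+\omega(s)\big).
\end{equation}
Along any sequence on which $|q(s)|/\omega(s)\to\infty$,
\begin{equation}\label{eq:neutral}
\big\|v_X(s)+\tfrac\kappa{4\beta}q(s)h\big\|_4=o(|q(s)|).
\end{equation}
\end{lemma}
\begin{proof}
Fix a small $\eta>0$. Since $\|v_X\|\to0$, there is $s_\eta$ after which the right side of \eqref{eq:step} is at most $\eta\|v_X\|+C\omega$. For integers $j\ge s_\eta-s$, put $f_j=v_X(s+j)$ and
\[
M=\sup_je^{-|j|/4}\|f_j\|,\qquad B=\eta M+C\omega(s).
\]
Then $\|f_{j+1}-e^\cL f_j\|\le Be^{|j|/4}$. Let $P_+,P_0,P_-$ be the spectral projections of $\cL$ on its positive, zero and negative eigenvalues. Solve the recursion backward from $j=\infty$ for $P_+f_j$, using boundedness. Solve it forward from the first index for $P_-f_j$, and from $j=0$ for $P_0f_j$. The nonzero eigenvalues have modulus at least $\frac12$, so
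\[
e^{-|j|/4}\|f_j-P_0f_0\|\le CB+C_\eta e^{-s/4}.
\]
Take the supremum and absorb the term $C\eta M$. Since $e^{-s/4}=o(\omega(s))$, we get $\|f_0-P_0f_0\|\le C\eta\|P_0f_0\|+C\omega(s)$ for large $s$. This proves \eqref{eq:neutral} in $L^2$, and also $\|v_X\|\le C(|q|+\omega)$.

Projecting \eqref{eq:step} on $h$ gives the second part of \eqref{eq:slow} for $1\le r\le2$. Comparison with a common earlier time extends it to $|r|\le2$. The first part then follows from \eqref{eq:L8}. Interpolating between $L^2$ and $L^8$ gives \eqref{eq:neutral}.
\end{proof}

\begin{lemma}\label{lem:depart}
Let $R$ be large and $\eta>0$ small. Let $s_0\to\infty$ along a sequence on which $|q(s_0)|/\omega(s_0)\to\infty$, and let $|x-X|=Re^{-s_0/2}$. Put
\[
A(s)=\frac\kappa{4\beta}q(s_0)R^2e^{s-s_0}.
\]
Then, for large $s_0$, we have $q(s_0)>0$ and
\begin{equation}\label{eq:depart}
\|v_x(s)+A(s)\|\le C(R^{-1}+\eta^{1/5})|A(s)|\qquad\text{whenever }s\ge s_0+1\text{ and }|A(s)|\le\eta .
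\end{equation}
The constant $C$ does not depend on $R$ or $\eta$.
\end{lemma}
\begin{proof}
In case (b), the times in question satisfy $s-s_0\le C\log s_0$, so $x$ is admissible. Put $A_j=A(s_0+j)$ and $E_j=\|v_x(s_0+j)+A_j\|/|A_j|$. Since $v_x(s_0,y)=v_X(s_0,y\pm R)$, \eqref{eq:neutral} gives $E_0\le C/R+o(1)$. The operator $e^\cL$ has norm $e$ and multiplies constants by $e$. By \eqref{eq:step},
\[
E_{j+1}\le E_j+C|A_j|^{1/5}(1+E_j)^{6/5}+C\omega(s_0)/|A_j| .
\]
Summing the geometric series gives $E_j\le C(R^{-1}+\eta^{1/5})$ while $|A_j|\le\eta$. A last step of length between $1$ and $2$ gives \eqref{eq:depart}.

If $q(s_0)<0$, then $\int v_x\rho\ge\eta/2$ at the time when $|A|=\eta$. This contradicts Proposition \ref{prop:rate}(i).
\end{proof}

\begin{proposition}\label{prop:profile}
If $|q(s)|/\omega(s)\to\infty$, then $q(s)>0$ for large $s$ and \eqref{eq:profile} holds.
\end{proposition}
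\begin{proof}
Take any sequence $(t,x)\to(T,X)$ with $t<T$ and $x\ne X$, and use the notation of Lemma \ref{lem:depart}. Define $s_1$ by $A(s_1)=\eta$, and put $\eta'=R^{-1}+\eta^{1/5}$. Along a subsequence, $w_x(s_1,\cdot)\to\kappa(1+c)^{-\alpha}$. By \eqref{eq:depart}, $c=(1+O(\eta'))\eta/(\alpha\kappa)$, so
\[
ce^{-s_1}=(1+O(\eta'))\frac{\beta-1}{4\beta}q(s_0)|x-X|^2 .
\]
By \eqref{eq:slow}, $q(s_0)\sim q(2|\log|x-X||)$. If $T-t\le e^{-s_1}$, Proposition \ref{prop:rate}(iv) gives $u(t,x)\sim\kappa(T-t+ce^{-s_1})^{-\alpha}$. If $T-t>e^{-s_1}$, parts (i) and (ii) of that proposition give $(T-t)^\alpha u(t,x)=\kappa+O(\eta)$, while $ce^{-s_1}=O(\eta)(T-t)$.

In both cases, the ratio of the two sides of \eqref{eq:profile} is $1+O(\eta')$. Let $R\to\infty$ and $\eta\to0$. The case $t=T$ follows by continuity.
\end{proof}

\section{Analysis of the curvature}\label{S:curvature}
\subsection{The curvature -- Assumption \ref{assum}(a)}
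\begin{proposition}\label{prop:curv-a}
In case (a), $s\,q(s)\to1$ almost surely on $\{T<\infty\}$.
\end{proposition}
\begin{proof}
We first exclude the event that $T\le K$ and $|q(n)|\le e^{-\delta n/2}$ for all large integers $n$. On this event, \eqref{eq:slow} gives $\|v_X(s)\|_4\le Ce^{-\delta s/2}$. Take $m=\lceil n^{3/4}\rceil$ and $\varrho=ne^{-\delta n/2}$. By $(*)$ and \eqref{eq:frames}, for every large $n$, the event $\cE$ with $J=1$ occurs for some
\[
t_*\in e^{-(1+\delta/2)n}\mathbb Z\cap[0,K],\qquad x^1\in\Gamma_n .
\]
There are at most $Ce^{(3/2+\delta/2)n}$ choices. By Proposition \ref{prop:smallball} with $\eta=\delta/4$, each has probability at most $e^{-(3/2+3\delta/4)n+o(n)}$. So the event is null.

Thus $|q(n)|>e^{-\delta n/2}$ for arbitrarily large $n$. By \eqref{eq:slow}, from such an $n$ onward the ratio $q(n+1)/q(n)$ is at least $e^{-\delta/4}$. Hence $\omega=o(q^2)$. Lemmas \ref{lem:step} and \ref{lem:neutral} and \eqref{eq:Riccati} give
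\[
q(n+1)-q(n)=-(1+o(1))q(n)^2 .
\]
Therefore $1/q(n+1)-1/q(n)\to1$, and \eqref{eq:slow} handles noninteger times.
\end{proof}

\subsection{The curvature -- Assumption \ref{assum}(b)}
Throughout this subsection we assume (b) and put
\[
\varsigma_n=\varsigma n^{-\theta},\qquad\lq_n=n^{4\nu-\theta},\qquad\uq_n=n^{5\nu-\theta}.
\]
We first show that the curvature cannot remain close to the noise level.

\begin{lemma}\label{lem:exit}
Almost surely on $\{T<\infty\}$, $\limsup_n|q(n)|/\uq_n=\infty$.
\end{lemma}
\begin{proof}
Put $m=\lceil\sqrt n\rceil$ and $M=n^{6\nu}$. Suppose that $T\le K$ and that the $\limsup$ is finite. By \eqref{eq:slow} and \eqref{eq:frames}, for every large $n$ there is a frame with $t_*\in n^{-\theta}e^{-n}\mathbb Z\cap[0,K]$ and $x_*\in\Gamma_n$ in which
\begin{equation}\label{eq:zone}
w(s,\cdot)\le2\kappa\quad\text{and}\quad\|v(s)\|\le M\e(s)\qquad\text{for all }s\in[m,n].
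\end{equation}
There are at most $Cn^\theta e^{3n/2}$ such frames. Fix one, and stop the process when \eqref{eq:zone} first fails. For $j=0,1,2$, let
\[
z_j=\frac{\kappa\,a_j}{2\beta\,\e(s)\sqrt{c_{jj}}},\qquad r=\frac{c_{02}}{\sqrt{c_{00}c_{22}}}.
\]
Then $|z_j|\le CM$. On $[m,n]$ we have $\e\le Cn^{-1/2}$ and $|\e'/\e|\le Cn^{-1/2}$. By \eqref{eq:Ito}, the drift and covariance of $z$ differ by $O(M^{3/2}n^{-1/4})$ and $O(Mn^{-1/2})$, respectively, from those of the generator
\[
\mathcal K=\tfrac12(\partial_0^2+\partial_1^2+\partial_2^2)+r\,\partial_0\partial_2+z_0\partial_0+\tfrac12z_1\partial_1 .
\]
Choose $L=CM$ so that $|z_2-2rz_0|\le L$, and set
\[
f(z)=\exp\big(-z_0^2-\tfrac12z_1^2\big)\cos\Big(\frac{z_2-2rz_0}L\Big).
\]
Direct differentiation gives $\mathcal Kf=-(\frac32+\frac1{2L^2})f$. In the region under consideration, $e^{-CM^2}\le f\le1$, $|\nabla f|\le CMf$ and $|\nabla^2f|\le CM^2f$. The error in the drift of $f(z)$ is therefore at most $CM^3n^{-1/4}f=o(M^{-2})f$. Thus the stopped process $e^{(3/2+cM^{-2})s}f(z(s))$ is a supermartingale, and \eqref{eq:zone} has probability at most
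\[
\exp\big(CM^2-(\tfrac32+cM^{-2})(n-m)\big).
\]
Since $nM^{-2}$ is much larger than $M^2+m+\log n$, the sum over all frames tends to zero.
\end{proof}

The following consequence of \eqref{eq:slow} will be used several times. For fixed $c>0$ and large $n$,
\begin{equation}\label{eq:window}
c\lq_n\le l\le n^{-1/2}\ \text{ and }\ |q(n)|\ge l\quad\Longrightarrow\quad|q(s)|\ge\tfrac l2\ \text{ for }|s-n|\le4n^\nu .
\end{equation}
Indeed, while $|q|\le l$, it changes by $o(n^{-\nu}l)$ per unit time.

\begin{lemma}\label{lem:match}
Fix $c>0$. Almost surely on $\{T<\infty\}$, as $n\to\infty$ through the integers with $|q(n)|\ge c\lq_n$,
\[
q(n)>0,\qquad q_n\sim q(n),\qquad x_n-X=o(e^{-n/2}),\qquad T-t_n=(1+o(q_n))e^{-n}.
\]
\end{lemma}
\begin{proof}
On the window $|s-n|\le4n^\nu$, we have $|q|/\omega\to\infty$ by \eqref{eq:window}. There $q$ is positive by Lemma \ref{lem:depart}, and $\log q$ changes by $o(1)$ per unit time by \eqref{eq:slow}. Put $s_*=-\log(T-t_n)=n+o(1)$. For every $x$,
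\begin{equation}\label{eq:H}
e^{\alpha(n-s_*)}H_n(t_n,x)=\kappa+\int v_x\big(s_*,e^{(s_*-n)/2}y\big)\rho(y)\,dy .
\end{equation}
At $x=X$, the right side is at least $\kappa-Cq(n)$.

Fix $R$ large and $\eta$ small, and suppose that $|x_n-X|=Re^{-s_0/2}$ with $s_0\le s_*-1$. By Lemma \ref{lem:one-b}, $s_0\ge n-2n^\nu$, so Lemma \ref{lem:depart} applies with $x=x_n$. If $A$ reaches $\eta$ before time $s_*$, then Proposition \ref{prop:rate}(i) and (ii) give $w_{x_n}(s_*,0)\le\kappa-c\eta$, contrary to \eqref{eq:tn}. Otherwise, $A(s_*)\ge cR^2q(n)$, and \eqref{eq:depart} bounds the right side of \eqref{eq:H} at $x_n$ by $\kappa-cR^2q(n)$. This contradicts the maximality of $x_n$. Hence $x_n-X=O(e^{-n/2})$.

By \eqref{eq:neutral}, at $x=X+e^{-s_*/2}z$ the right side of \eqref{eq:H} equals $\kappa-\frac\kappa{4\beta}q(n)(z^2+o(1))$. The error is locally uniformly small together with two derivatives in $z$. So the maximizer is $z=o(1)$ and $q_n\sim q(n)$. The identity $H_n(t_n,x_n)=\kappa$ gives $s_*-n=o(q(n))$.
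\end{proof}

We can now prove a discrete version of \eqref{eq:heuristic}.

\begin{proposition}\label{prop:increments}
There are constants $\eta_n\to0$, events $\cR_n\in\G_n$ and $\G_{n+1}$-measurable random variables $\Delta_n$ such that, on $\cR_n$,
\begin{gather}
\lq_n\le q_n\le\eta_n,\qquad|\Delta_n|\le C\eta_nq_n,\label{eq:inc0}\\
\E[\Delta_n\mid\G_n]=(1+O(\eta_n))\frac{\varsigma_n^2}{q_n}-(1+O(\eta_n))q_n^2,\qquad\E[\Delta_n^2\mid\G_n]=(1+O(\eta_n))(\varsigma_n^2+q_n^4),\label{eq:inc}
\end{gather}
with deterministic implied constants. Call step $n$ \emph{regular} if $\cR_n$ occurs, $t_{n+1}\le t_n+e^{-n}$, and $q_{n+1}=q_n+\Delta_n$. Almost surely on $\{T<\infty\}$, every large $n$ with $|q(n)|\ge\frac12\lq_n$ and $q_n\ge\lq_n$ is regular.
\end{proposition}
\begin{proof}
On $\{t_n<\infty\}$, use the frame $(t_*,x_n)$ with $t_*=t_n+e^{-n}$, which is known at time $t_n$. In this frame, $a_1(n)=0$ and $a_2(n)=q_n$. For $j=1,2,3$, define
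\[
\xi_j=\int_n^{\bar s}e^{(1-j/2)(n+1-s)}\,dm_j(s).
\]
Here $\bar s$ is the first similarity time at which $t_{n+1}$ is reached, or $s=n+2$, or $\sup_yw\ge2\kappa$, or the vector of these integrals has length $n^\nu\varsigma_n$. Then $\E[\xi\mid\G_n]=0$ and $|\xi|\le n^\nu\varsigma_n$. The brackets of $\xi$ are bounded by $C\varsigma_n^2$.

The exponential martingale inequality and Borel--Cantelli show that the last stopping rule is eventually irrelevant. On $\{T<\infty\}$, \eqref{eq:tn} and Proposition \ref{prop:rate}(i) show that, for large $n$, the integrals stop at $t_{n+1}=t_*-e^{-n-r_n}$, where $r_n\to1$. They also show that $\|v\|\to0$ on $[n,n+2]$. By \eqref{eq:Ito} and \eqref{eq:cij},
\[
[\xi_2,\xi_2]/\varsigma_n^2\to1,\qquad[\xi_1,\xi_3]/\varsigma_n^2\to-1 .
\]
The event $\{T<\infty\}=\{\sup_nt_n<\infty\}$ belongs to $\bigvee_n\G_n$. Dominated convergence for conditional expectations along a filtration (Hunt's lemma) therefore gives, almost surely on this event,
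\begin{equation}\label{eq:cov}
\E[\xi_2^2\mid\G_n]/\varsigma_n^2\to1,\qquad\E[\xi_1\xi_3\mid\G_n]/\varsigma_n^2\to-1 .
\end{equation}

Now let $n\to\infty$ with $|q(n)|\ge\frac12\lq_n$, and write $q=q_n$. Then $|\xi|=o(q)$. Lemma \ref{lem:match} applies at $n$ and at $n+1$. It gives $r_n=1+o(q)$ and $x_{n+1}-x_n=o(e^{-n/2})$. Together with \eqref{eq:frames} and Lemma \ref{lem:neutral}, it also gives
\[
\big\|v(s)+\tfrac\kappa{4\beta}qh\big\|=o(q),\qquad\|v(s)\|_4=O(q)\qquad\text{for }n\le s\le n+2 .
\]
In particular, the $\G_n$-measurable quantity $c_n=e^{-1/2}a_3(n)/q$ tends to zero. Define
\[
\Psi(z)=-\frac{2\beta}\kappa\int v\big(n+r_n,\ z+e^{(r_n-1)/2}y\big)\rho(y)\,dy .
\]
Up to an affine transformation, $\Psi(z)$ is $H_{n+1}(t_{n+1},x_n+e^{-(n+r_n)/2}z)$. Hence $\Psi$ has a critical point $z_*=o(1)$ such that $q_{n+1}=(1+o(q))\Psi''(z_*)$. On $[-1,1]$ we have $\Psi''=(1+o(1))q$, while $\Psi'''$ and $\Psi''''$ are $o(q)$.

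Since $r_n=1+o(q)$, we have $\Psi^{(j)}(0)=a_j(n+r_n)+o(q^2)$. Integrating \eqref{eq:Ito} and using \eqref{eq:Riccati} gives
\[
\Psi'(0)=\xi_1+O(q^2),\qquad\Psi''(0)=q-q^2+\xi_2+o(q^2),\qquad\Psi'''(0)=c_nq+\xi_3+O(q^2).
\]
The mean value theorem first gives $z_*=O(q+|\xi|/q)$. Thus $\Psi''=q+O(q^2+|\xi|)$ between $0$ and $z_*$, and consequently
\[
z_*=-\frac{\xi_1}q+O\Big(q+\frac{|\xi|^2}{q^2}\Big).
\]
Insert this into $\Psi''(z_*)=\Psi''(0)+\Psi'''(0)z_*+o(q)z_*^2$. The result is
\begin{equation}\label{eq:expansion}
q_{n+1}-q_n=-q_n^2+\xi_2-c_n\xi_1-\frac{\xi_1\xi_3}{q_n}+e_n,\qquad e_n=o\Big(q_n^2+\frac{|\xi|^2}{q_n}\Big).
\end{equation}

Any almost surely null sequence is almost surely eventually dominated by some deterministic null sequence. Choose $\eta_n\ge n^{-\nu}$, tending to zero, that dominates in this sense the errors in \eqref{eq:cov} on $\{T<\infty\}$. Require it also to dominate $q_n$, $|c_n|$ and the relative error in \eqref{eq:expansion}, each multiplied by the indicator of $\{T<\infty,\ |q(n)|\ge\frac12\lq_n\}$.

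Let $\cR_n$ be the event that $\lq_n\le q_n\le\eta_n$, that $|c_n|\le\eta_n$, and that the errors in \eqref{eq:cov} are at most $\eta_n$. On $\cR_n$, regard the equality in \eqref{eq:expansion} as the definition of $e_n$. Let $\Delta_n$ be its right side, with $e_n$ truncated to modulus at most $\eta_n(q_n^2+|\xi|^2/q_n)$. Off $\cR_n$, set $\Delta_n=0$. On $\cR_n$ we have $|\xi|\le Cn^{-3\nu}q_n$ and $\Delta_n=-q_n^2+\xi_2+O(\eta_n(q_n^2+|\xi|))$. The estimates \eqref{eq:inc0} and \eqref{eq:inc} follow.
\end{proof}

For $0<p<1$, Taylor's formula and \eqref{eq:inc} give, on $\cR_n$ and for large $n$,
\begin{equation}\label{eq:Lyap}
\E\big[(q_n+\Delta_n)^{-p}\mid\G_n\big]\le q_n^{-p}\Big(1+2q_n-\frac{p(1-p)}4\,\frac{\varsigma_n^2}{q_n^2}\Big)\le q_n^{-p}+1 .
\end{equation}

\begin{lemma}\label{lem:trap}
Almost surely on $\{T<\infty\}$, all sufficiently late steps are regular, and $q(n)\sim q_n\ge\lq_n$.
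\end{lemma}
\begin{proof}
Write $n'=n-\lceil3n^\nu\rceil$. For a large $n_0$, let $\mathsf n$ be the first $n\ge n_0$ such that
\[
q_n\ge\uq_n,\qquad q_{n'}\ge\uq_{n'},\qquad|x_n-x_{n'}|\le e^{-n'/2}.
\]
This is a $(\G_n)$-stopping time. By Lemma \ref{lem:exit}, \eqref{eq:window} and Lemma \ref{lem:match}, it is almost surely finite on $\{T<\infty\}$.

Choose $p<1$ with $p(\theta-4\nu)>1$. For $n\ge\mathsf n$, let $V_n=q_n^{-p}$ if all steps in $[\mathsf n,n)$ are regular, and $V_n=0$ otherwise. By \eqref{eq:Lyap}, $\lq_n^pV_n+\sum_{j\ge n}\lq_j^p$ is a nonnegative supermartingale from time $\mathsf n$ on. Hence
\begin{equation}\label{eq:hit}
\Pro\big(\text{for some }n\ge\mathsf n,\text{ all steps in }[\mathsf n,n)\text{ are regular and }q_n<\lq_n\big)\le n_0^{-p\nu}+\sum_{j\ge n_0}\lq_j^p .
\end{equation}
The right side tends to zero as $n_0\to\infty$.

Now fix a typical explosion, take $n_0$ large, and let $n=\mathsf n$. By Lemma \ref{lem:one-b}, $|x_{n'}-X|\le2e^{-n'/2}$. Then \eqref{eq:frames} and \eqref{eq:slow} give $q_{n'}\le C(|q(n')|+\omega(n'))$. Thus $|q(n')|\ge c\uq_{n'}$, and \eqref{eq:window} gives $|q(\mathsf n)|\ge\lq_{\mathsf n}$.

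For $n\geq\mathsf n$, the bound $|q(n)|\ge\frac12\lq_n$ implies $q(n+1)\sim q_{n+1}$, by \eqref{eq:window} and Lemma \ref{lem:match}. By induction and Proposition \ref{prop:increments}, the steps from $\mathsf n$ onward are regular for as long as $q_n\ge\lq_n$. So the conclusion can fail only if the event in \eqref{eq:hit} occurs for all large $n_0$. This has probability zero.
\end{proof}

\begin{proposition}\label{prop:curv-b}
In case (b), statements (i), (ii) and (iii) of Theorem \ref{thm:main} hold.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:trap} and \eqref{eq:slow}, $q(s)\sim q_{\lfloor s\rfloor}$, so it suffices to study $q_n$. Fix a large $n_0$. Let $\cI_n\in\G_n$ be the event that all steps in $[n_0,n)$ are regular, and let $\cI=\bigcap_n\cI_n$. On $\cI$ we have $\sup_nt_n<\infty$. By Lemma \ref{lem:trap}, $\cI$ increases to $\{T<\infty\}$, up to a null set, as $n_0\to\infty$. It therefore suffices to prove the results on $\cI$.

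\emph{The case $\theta>\frac32$.} Choose $\eta>0$ with $4\eta<2\theta-3$, and $p<1$ with $p(1+\eta)>1$. By \eqref{eq:Lyap}, the process
\[
(n^{1+\eta}q_n)^{-p}\mathbf 1_{\cI_n}+\sum_{j\ge n}j^{-p(1+\eta)},\qquad n>n_0,
\]
is a nonnegative supermartingale. So $1/q_n=O(n^{1+\eta})$ almost surely on $\cI$.

Let $Y_n=(q_n+\Delta_n)^{-1}-q_n^{-1}$ on $\cR_n$, and $Y_n=0$ elsewhere. By \eqref{eq:inc}, on $\cI$,
\[
\E[Y_n\mid\G_n]=1+o(1)+O(\varsigma_n^2q_n^{-3})\to1,\qquad\sum_nn^{-2}\E[Y_n^2\mid\G_n]\le C\sum_nn^{-2}\big(1+\varsigma_n^2q_n^{-4}\big)<\infty .
\]
Martingale convergence and Kronecker's lemma give $1/(nq_n)\to1$.

\emph{The case $\theta\le\frac32$.} Put $h_n=\varsigma_n^{2/3}$ and $z_n=q_n/h_n$. Then $\sum h_n=\infty$ and $h_n/h_{n+1}=1+(k+o(1))h_n$. Here $k=0$ if $\theta<\frac32$, and $k=\varsigma^{-2/3}$ if $\theta=\frac32$. Let $z_n'=(q_n+\Delta_n)/h_{n+1}$, which equals $z_{n+1}$ at a regular step. On $\cR_n$, Proposition \ref{prop:increments} gives $|z_n'-z_n|=o(z_n)$ and
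\begin{align*}
\E[z_n'-z_n\mid\G_n]&=h_n\big(z_n^{-1}+kz_n-z_n^2+o(z_n^{-1}+z_n^2)\big),\\
\E[(z_n'-z_n)^2\mid\G_n]&=h_n\big(1+o(1+z_n^3)\big),
\end{align*}
with uniform errors. For $V(z)=z+z^{-1/2}$, Taylor's formula then gives $\E[V(z_n')\mid\G_n]\le(1-h_n)V(z_n)+Ch_n$ on $\cR_n$. Consequently,
\begin{equation}\label{eq:tight}
\limsup_n\E\big[V(z_n)\mathbf 1_{\cI_n}\big]\le C .
\end{equation}

Consider the diffusion on $(0,\infty)$ given by
\begin{equation}\label{eq:limitSDE}
dZ=\big(Z^{-1}+kZ-Z^2\big)d\tau+dB .
\end{equation}
By Feller's test, it never reaches $0$ or $\infty$. Its speed measure is finite, so it is ergodic, with invariant law
\[
\pi(dz)\propto z^2\exp\big(kz^2-\tfrac23z^3\big)\,dz .
\]
We use the diffusion approximation theorem \cite[Theorem 7.4.1]{EK}. Suppose that an adapted sequence has vanishing jumps, and that its conditional drift and variance per unit time converge locally uniformly to those of a well-posed, nonexplosive diffusion. The theorem says that the sequence converges in law to that diffusion whenever its initial laws converge.

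Fix $S>0$, and let $n^-$ be the largest index with $\sum_{j=n^-}^{n-1}h_j\ge S$. Then $n^-\to\infty$, so $\Pro(\cI_{n^-}\setminus\cI)\to0$. Condition on $\cI_{n^-}$ and run $z_j$ from $n^-$ to $n$, giving step $j$ duration $h_j$. At the first irregular step, use $z_j'$ if $\cR_j$ occurs; otherwise, and at all later steps, use an independent Euler scheme for \eqref{eq:limitSDE}. This modification affects an event of vanishing probability, and the modified sequence satisfies the hypotheses of the approximation theorem. Its initial laws are tight by \eqref{eq:tight}.

Let $P_S$ be the transition kernel of \eqref{eq:limitSDE}. It follows that every subsequential limit of the law of $z_n$ given $\cI$ has the form $\mu P_S$, where $\int V\,d\mu\le C/\Pro(\cI)$. Such measures $\mu$ form a tight family on $(0,\infty)$, so $\mu P_S\to\pi$ uniformly over them as $S\to\infty$. The law of $z_n$ given $\cI$ therefore converges to $\pi$. Since $n^{2\theta/3}q_n=\varsigma^{2/3}z_n$, this proves (ii) and (iii).
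\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:rate} gives the rate of explosion, the existence of a blow-up point, and the continuous extension. Lemmas \ref{lem:one-a} and \ref{lem:one-b} give uniqueness of the point. Proposition \ref{prop:curv-a} in case (a), and Lemma \ref{lem:trap} in case (b), show that $|q(s)|/\omega(s)\to\infty$. Proposition \ref{prop:profile} then gives \eqref{eq:profile}. Statements (i)--(iii) are Propositions \ref{prop:curv-a} and \ref{prop:curv-b}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Set $t=T$ in \eqref{eq:profile}. Then \eqref{eq:HV} is equivalent to $s\,q(s)\to1$. In cases (ii) and (iii), a positive probability for this event would force the limit law to have an atom, at $1$ or at $0$ respectively. It has none. The Fr\'echet limit is a restatement of (iii).

In all cases, $q(s)\to0$ and $q(s)$ is eventually bounded below by a negative power of $s$. If $\beta\le3$, then $2\alpha\ge1$ and $u(T,\cdot)$ is not integrable, so Fatou's lemma gives divergence of the $L^1$ norm. If $\beta>3$, then \eqref{eq:profile} dominates $u(t,X+x)$ near $(T,X)$ by the integrable function $C|x|^{-2\alpha}|\log|x||^C$.
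\end{proof}

\end{document}
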